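# The Dynamical Transition of the Ising $p$-Spin Glass: Glauber Dynamics from a Random Start

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider Glauber dynamics for the Ising pure $p$-spin glass, run at a fixed inverse temperature $\beta$ from a uniformly random configuration. Statistical physics predicts that it equilibrates in polynomial time below the dynamical (shattering) threshold, and needs exponential time above it. We prove both halves of this prediction, up to a factor $1+o_p(1)$ in the threshold.

Let $\beta_*=\sqrt{2\log p/p}$, fix $\varepsilon>0$, and let $p$ be large. If $\beta\le(1-\varepsilon)\beta_*$, the dynamics samples from the Gibbs measure with vanishing total variation error in $N^{1+o(1)}$ steps. If $(1+\varepsilon)\beta_*\le\beta\le1/2$, the error stays close to one for exponentially many steps. Earlier sampling guarantees for this model fell short of $\beta_*$ by a factor diverging with $p$.

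The proof uses neither stochastic localization nor annealing. Its key step is a logarithmic Sobolev inequality in the disorder, which bounds the distance to equilibrium by the overlap of two copies of the dynamics run backward in time.

## 1 Introduction

Fix $p\ge3$ and $\beta>0$. The Ising pure $p$-spin Hamiltonian on $\Sigma_N=\{-1,1\}^N$ is
$$
H(x)=\langle g,\phi(x)\rangle,\qquad \phi(x)=\beta N^{-(p-1)/2}x^{\otimes p},
$$
where $g$ is a standard Gaussian vector in $(\mathbb R^N)^{\otimes p}$. Its covariance is $N\beta^2R(x,y)^p$, with $R(x,y)=\langle x,y\rangle/N$. The Gibbs measure is
$$
\mu(x)=\frac{2^{-N}e^{H(x)}}{Z},\qquad Z=2^{-N}\sum_xe^{H(x)}.
$$
One step of Glauber dynamics picks a uniformly random site and resamples its spin from the conditional law under $\mu$. Let $\rho_t$ be the law, given $g$, of the state after $t$ steps from a uniformly random configuration.

A basic prediction about mean-field glasses is that $\rho_t$ approaches $\mu$ in polynomial time when $\beta$ is below a dynamical threshold, and only in exponential time above it [KT87, CHS93, CK93]. For the Ising model and large $p$, the predicted threshold is $(1+o_p(1))\beta_*$ [FLPR12, Ala24], where
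$$
\beta_*=\sqrt{\frac{2\log p}{p}} .
$$

Huang, Montanari and Pham [HMP24] used algorithmic stochastic localization to sample the spherical model in total variation, up to a constant factor from its dynamical threshold. They gave evidence that localization cannot go further, left the Ising model open, and recorded the random-start prediction as a conjecture. It is also described as an open prediction in [DHMR26].

The usual routes to mixing are blocked here.

- Mixing from the worst start is exponentially slow far below $\beta_*$ [KW26], so there is no useful spectral gap.
- The localization path is predicted to cross a first-order transition before shattering occurs [GDKZ24].
- The uniform measure has relative entropy of order $N$ with respect to $\mu$. One must therefore show that a trajectory starting far from equilibrium avoids the metastable states.

In this paper we prove the prediction for the Ising model, asymptotically in $p$. The algorithm is the unmodified Glauber dynamics, and the number of steps is nearly linear.

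### 1.1 Further background and related work

For $p=2$, sampling in total variation is now known throughout the high-temperature phase, by localization [LSS26], by simulated annealing [DHMR26, HLY26], and by Glauber dynamics [Ope26].

For Ising models with $p\ge3$, rapid mixing at high temperature was proved in [ABXY24, AJKPV24], and sampling in normalized Wasserstein distance in [AMS23]. All of these results stop short of $\beta_*$ by a factor diverging with $p$. For spherical models, simulated annealing is known to reach the localization threshold of [HMP24]; see [HMRW24].

In the negative direction, shattering of the Ising Gibbs measure was proved in [GJK23]. El Alaoui [Ala24] extended it down to $(1+o_p(1))\beta_*$ and deduced the failure of stable algorithms. Shattering traps a trajectory that starts in equilibrium. It does not by itself prevent a trajectory from a random start from populating the clusters correctly over a long time. Our lower bound rules this out.

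Several of our ingredients have precedents.

- Planting is a standard device [AC08].
- Controlling a glassy dynamics through static estimates is the idea behind the bounding flows of [BGJ20].
- The first moment computation in Section 8 is of the same kind as that of [Ala24].
- Lemma 3.2 is a two-scale argument in the style of [GOVW09].
- Bounding non-equilibrium response by entropy production goes back to [CDK97].
- Revealing a small set of spins to test overlaps is related to [Mon08].

### 1.2 Notations

We write $x^i$ for $x$ with spin $i$ flipped, and $D_iF(x)=F(x^i)-F(x)$. Set
$$
d_i=D_iH,\qquad c(d)=\frac1{1+e^{-d}},\qquad c_i=c(d_i),
$$
so that an update at $i$ flips the spin with probability $c_i$. The gradient $\nabla$ always acts on $g$. We use the parameters
$$
\kappa=\beta/\beta_*,\qquad n=N\beta_*^2,\qquad \lambda=p\beta^2=2\kappa^2\log p,
$$
and the normalized energy $\mathsf e(x)=H(x)/(n\kappa)$.

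Throughout, $\varepsilon\in(0,1)$ is fixed, $p$ is large depending on $\varepsilon$, and $N$ is large depending on $(\varepsilon,p,\beta)$. We set
$$
\zeta=\varepsilon^2/3000,\qquad r=p^{-1+\varepsilon/2}.
$$
Note that $rN/n\to\infty$ as $p\to\infty$. The constants $C,C'$ are absolute, while $C_p$ may depend on $(p,\beta)$.

## 2 Main result

### 2.1 Statement

**Theorem 2.1.** *For every $\varepsilon\in(0,1)$ there is $p_0$ such that the following holds for all $p\ge p_0$.*

*(a) If $0<\beta\le(1-\varepsilon)\beta_*$, then for all large $N$ and all $t\ge N\exp(\sqrt{\log N})$,*
$$
\mathbb E\,\mathrm{TV}(\rho_t,\mu)\le N^{-2/5}.
$$

*(b) If $(1+\varepsilon)\beta_*\le\beta\le1/2$, there is $c_0>0$ such that for all large $N$ and all $t\le e^{c_0N}$,*
$$
\mathbb E\,\mathrm{TV}(\rho_t,\mu)\ge1-e^{-c_0N}.
$$

**Remark 2.2.** The theorem locates the transition to leading order in $p$. It does not give the exact threshold at fixed $p$, and it does not cover the spherical model. The bound $\beta\le1/2$ is used only to compare $\mu$ with the planted model.

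### 2.2 Motivation for the proof

Given the current configuration, the disorder in the planted model is Gaussian. The distance to equilibrium is therefore bounded by the gradient in $g$ of the log-density of the dynamics.

This gradient is a conditional expectation of a sum over past updates. Recent updates are controlled by the entropy they dissipate. An old update is damped by the $(p-2)$-th power of the overlap between two independent reconstructions of the past. So small backward overlaps imply small entropy.

The converse also holds, provided the entropy bound survives revealing a few past spins. Since $p$ is large, each pass through this loop improves the estimates, until the entropy is $o(1)$.

To start the loop we need the two reconstructions to differ in many more than $N/p$ spins. A typical configuration at energy $\mathsf e$ has a fraction of about $p^{-\mathsf e^2}$ of spins that flip easily, which is enough when $\mathsf e<1$. A maximum principle shows that the dynamics does not overshoot the equilibrium energy $\mathsf e=\kappa$. The same principle, combined with the isolation of typical Gibbs samples, gives part (b).

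## 3 Preliminaries

### 3.1 Planted model and backward copies

Under $\mathbb P_0$, let $g$ be standard Gaussian and $x$ independent and uniform. Under $\mathbb P$, let $x$ be uniform and $g\sim\mathcal N(\phi(x),I)$. Then $d\mathbb P/d\mathbb P_0=e^{H(x)-N\beta^2/2}$, and under $\mathbb P$ the law of $x$ given $g$ is $\mu$. The energy $\mathsf e(x)$ has law $\mathcal N(0,1/n)$ under $\mathbb P_0$ and $\mathcal N(\kappa,1/n)$ under $\mathbb P$.

The update at $i$ acts by $\Pi_iF=F+c_iD_iF$. This is the conditional expectation under $\mathbb P$ given $g$ and the other spins. Write $\mathrm{Var}_iF=\Pi_iF^2-(\Pi_iF)^2$.

Let $\omega=(i_1,i_2,\dots)$ be the i.i.d. uniform sequence of updated sites. Let $\mathbb Q$ be the law of $(\omega,g,(X_k)_{k\ge0})$ when $(g,X_0)\sim f_0\mathbb P$. We consider two starts:

- the *uniform start* $f_0=e^{N\beta^2/2-H}$, for which $(g,X_0)\sim\mathbb P_0$;
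- the *stationary start* $f_0=1$.

Given $\omega$, the pair $(g,X_k)$ has $\mathbb P$-density $f_k=\Pi_{i_k}f_{k-1}$. In particular $\mathbb Q(f_k(X_k)<e^{-A})\le e^{-A}$ for every $A$.

For both starts and $u\ge0$, we have $\mathbb Q(\mathsf e(X_0)<-u)\le e^{-nu^2/2}$. Since $\Pi_i$ does not increase the supremum of a function, the law of $(g,X_k)$ restricted to $\{\mathsf e(X_0)\ge-u\}$ is at most
$$
e^{n(\kappa^2/2+\kappa u)}\,\mathbb P=e^{n\kappa(\mathsf e+u)}\,\mathbb P_0. \tag{3.1}
$$

Fix $t$ and let $\mathcal F_t=\sigma(\omega,g,X_t)$. Given $\mathcal F_t$, the path run backward is a Markov chain. From $X_k=x$ it moves to $x^{i_k}$ with probability
$$
c_{i_k}(x)\,f_{k-1}(x^{i_k})/f_k(x), \tag{3.2}
$$
and otherwise stays at $x$. A *backward copy* $X'$ is a conditionally independent copy of $(X_k)_{k\le t}$ given $\mathcal F_t$. Put $R_{k,t}=R(X_k,X_k')$.

By (3.2), the joint law of $\omega$, $g$ and both paths on $[k,t]$ has density
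$$
\frac{f_k(X_k)\,f_k(X_k')}{f_t(X_t)} \tag{3.3}
$$
with respect to the same law for the stationary start.

Finally, for $\sigma\in\Sigma_N$, multiplying $g$ entrywise by $\sigma^{\otimes p}$ and every configuration by $\sigma$ preserves $\mathbb P$, $\mathbb Q$, $f_k$ and all overlaps. We call this *gauge symmetry*.

### 3.2 Basic estimates

**Lemma 3.1.** *We have $|D_i\phi|^2\in[2\lambda,4\lambda]$, and for all $x,y,i,j$,*
$$
|\langle D_i\phi(x),D_j\phi(y)\rangle|\le4\lambda p\Big(\mathbf 1_{i=j}+\frac1N\Big)\min\Big(1,|R(x,y)|+\frac4N\Big)^{p-2}.
$$

*Proof.* First, $|D_i\phi|^2=2N\beta^2(1-(1-2/N)^p)$. For $i\ne j$, the inner product is $N\beta^2$ times a second difference of $s\mapsto s^p$ with steps $\pm2/N$. For $i=j$, it is $2N\beta^2$ times a first difference. Apply the mean value theorem. ∎

Thus the covariance of $(d_i(x))_{i\le N}$ under $\mathbb P_0$ has norm at most $8\lambda p$. A union bound over $x$ shows that, for a suitable $C_p$, the event
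$$
\mathcal E=\Big\{\sum_id_i(x)^2\le C_pN\ \text{ for all }x\Big\}
$$
has $\mathbb P_0$-probability at least $1-e^{-N}$.

For an interval of steps, let $\ell_i$ be the number of updates of site $i$ in it. Let $\Omega_t$ be the event that every interval of at most $N$ steps in $[1,t]$ satisfies $\sum_ie^{\ell_i}\le10N$. These events decrease in $t$, and
$$
\mathbb Q(\Omega_{N^2}^c)\le N^{-10}. \tag{3.4}
$$
Indeed, $\mathbb Ee^{\ell_i}\le e^{e-1}<6$, and the probability that some $\ell_i$ exceeds $\frac14\log N$ is superpolynomially small. After truncating at that level, the bounded differences inequality applies.

### 3.3 A logarithmic Sobolev inequality in the disorder

We use Gross's inequalities [Gro75]. For a Gaussian measure with identity covariance, $\mathrm{Ent}(F^2)\le2\mathbb E|\nabla F|^2$. For the uniform measure on $\Sigma_N$, $\mathrm{Ent}(M^2)\le\frac12\sum_i\mathbb E(D_iM)^2$.

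**Lemma 3.2.** *If $\kappa\le1$, then for every $F(g,x)$ smooth in $g$,*
$$
\mathrm{Ent}_{\mathbb P}(F^2)\le Cp^3\,\mathbb E_{\mathbb P}\Big[\sum_i\mathrm{Var}_iF+|\nabla F|^2\Big].
$$

*Proof.* Let $M(x)^2=\mathbb E_{\mathbb P}[F^2\mid x]$. The chain rule for entropy gives
$$
\mathrm{Ent}_{\mathbb P}(F^2)\le2\mathbb E_{\mathbb P}|\nabla F|^2+\tfrac12\sum_i\mathbb E(D_iM)^2.
$$

Fix $x$ and $i$, and let $v_i=D_i\phi(x)/|D_i\phi(x)|$. The laws of $g$ given $x$ and given $x^i$ agree on $v_i^\perp$. Along $v_i$ they have Gaussian densities $\varphi_\mp$, with variance one and means $\mp|D_i\phi|/2$. On $[-1,1]$ both densities are at least $e^{-1-\lambda}/C\ge p^{-2}/C'$.

Let $u_-(z)$ and $u_+(z)$ be the $L^2$ norms of $F(\cdot,x)$ and $F(\cdot,x^i)$ over the $v_i^\perp$ component, at $\langle g,v_i\rangle=z$. Let $\bar u_\pm$ be their averages over $[-1,1]$. The Gaussian Poincaré inequality and the lower bound on $\varphi_\pm$ give
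$$
\int(u_\pm-\bar u_\pm)^2\varphi_\pm\le Cp^2\int(u_\pm')^2\varphi_\pm,\qquad
(\bar u_+-\bar u_-)^2\le Cp^2\int\frac{\varphi_+\varphi_-}{\varphi_++\varphi_-}(u_+-u_-)^2 .
$$
We have $M(x)=\|u_-\|_{L^2(\varphi_-)}$ and $M(x^i)=\|u_+\|_{L^2(\varphi_+)}$. Moreover, $|u_\pm'|$ and $|u_+-u_-|$ are at most the corresponding norms of $\langle v_i,\nabla F\rangle$ and $D_iF$. Averaging over $x$,
$$
\mathbb E(D_iM)^2\le Cp^2\,\mathbb E_{\mathbb P}\big[\mathrm{Var}_iF+\langle v_i,\nabla F\rangle^2\big].
$$
By Lemma 3.1, the Gram matrix of $(v_i)_i$ has norm at most $3p$. Summing over $i$ completes the proof. ∎

### 3.4 Local fields at a given energy

**Lemma 3.3.** *Fix $\chi\in(0,1)$. Let $|\mathsf e|\le1$, let $\psi:\mathbb R\to[0,1]$ be $1$-Lipschitz, and let $\bar\psi$ be its mean under $\mathcal N(-2\lambda\mathsf e/\kappa,\,4\lambda)$. For $G\ge\max(\bar\psi,1/p)$,*
$$
\mathbb P_0\Big(\Big|\frac1N\sum_i\psi(d_i)-\bar\psi\Big|>\chi G\ \Big|\ \mathsf e(x)=\mathsf e\Big)\le4e^{-\chi^2GN/20}.
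$$

*Proof.* For fixed $x$ and $i\ne j$,
$$
\mathrm{Var}(d_i)=-2\,\mathrm{Cov}(d_i,H)=4\lambda+O(N^{-1}),\qquad
\mathrm{Cov}(d_i,d_j)=\frac{4\lambda(p-1)}N+O(N^{-2}).
$$
Conditionally on $H$, the $d_i$ are therefore exchangeable Gaussians with mean $-2\lambda\mathsf e/\kappa+o(1)$, variance $4\lambda+o(1)$, and covariance $-4\lambda/N+O(N^{-2})$.

Adding one independent Gaussian of variance $O(1/N)$ to all of them makes them i.i.d. With probability at least $1/2$, this shift changes the empirical average by $o(1)$. So the probability in question is at most twice the probability that the i.i.d. average deviates from its mean by $\chi G/2$. Bernstein's inequality concludes. ∎

## 4 Proof of Theorem 2.1(a)

### 4.1 Statement of main technical results

The first proposition compares the dynamics with equilibrium at high energies. It is used in both parts of the theorem. Let $\Xi=\frac12(\kappa-1)_+^2$ if $\kappa\le10$, and $\Xi=\frac12\kappa^2$ otherwise.

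**Proposition 4.1.** *Let $\beta\le1$ and take the uniform start. There are decreasing events $\mathcal A_k\subseteq\mathcal E$ with*
$$
\mathbb Q(\mathcal A_k^c)\le4(k+1)e^{-n\zeta^2/32}
$$
*such that, on $\{\mathsf e\ge\min(\kappa,1)\}$, the law of $(g,X_k)$ restricted to $\mathcal A_k$ has $\mathbb P$-density at most*
$$
(k+1)\exp\big(n[\Xi+21\zeta\max(\kappa,1)]\big).
$$

The next three propositions assume $\kappa\le1-\varepsilon$.

**Proposition 4.2.** *For both starts, and all $0\le k\le t\le N^2$ with $t-k\ge N$,*
$$
\mathbb Q(|R_{k,t}|>1-r/100)\le e^{-N/p}.
$$

Let $m$ be the even element of $\{p-3,p-2\}$. Set
$$
\delta_0=e^{-\log^3p},\qquad T=T(\delta)=\big\lceil e^{\sqrt{\log(1/\delta)}}\big\rceil,\qquad \nu=\delta/100 .
$$
We say that $\mathsf D(\delta)$ holds if, for both starts and all $0\le k\le t\le N^2$ with $t-k\ge TN$,
$$
\mathbb Q\big(\Omega_t\cap\{R_{k,t}^m>\delta^{20}\}\big)\le e^{-\delta N}.
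$$

For a time $s$ and a set $B\subseteq[N]$, let $\mathbb Q^B$ be $\mathbb Q$ conditioned on $X_{s,i}=1$ for all $i\in B$. By gauge symmetry this event has probability $2^{-|B|}$ given $\omega$. For $t\ge s$, let $f_t^B$ be the $\mathbb P$-density of $(g,X_t)$ given $\omega$ under $\mathbb Q^B$. Define the Rényi-type divergence
$$
\mathcal R_t=\frac1\nu\log\mathcal Z_t,\qquad \mathcal Z_t=\mathbb E_{\mathbb Q^B}\big[\mathbf 1_{\Omega_t}f_t^B(X_t)^\nu\big].
$$

**Proposition 4.3.** *Suppose $\mathsf D(\delta)$ holds with $N^{-1/10}\le\delta\le\delta_0$. For both starts, $s\le T^3N$, $|B|\le\delta N/4$ and $s+T^3N\le t\le N^2$, we have $\mathcal R_t\le\delta^{19}N$.*

**Proposition 4.4.** *If $N^{-1/160}\le\delta\le\delta_0$, then $\mathsf D(\delta)$ implies $\mathsf D(\delta^{16})$.*

In both statements, the required size of $N$ does not depend on $\delta$.

### 4.2 Proof of the theorem

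For large $p$,
$$
(1-r/100)^m\le\exp(-p^{\varepsilon/2}/200)\le\delta_0^{320}.
$$
So Proposition 4.2 gives $\mathsf D(\delta)$ for every $\delta\in[\delta_0^{16},\delta_0]$. The number $N^{-1/10}$ is obtained from some such $\delta$ by repeatedly taking 16th powers. Proposition 4.4 therefore gives $\mathsf D(N^{-1/10})$.

Apply Proposition 4.3 with $\delta=N^{-1/10}$, the uniform start, $s=0$ and $B=\emptyset$. At $t=T^3N\le N\exp(\sqrt{\log N})$ we obtain $\mathcal R_t\le N^{-9/10}$. Using $y^\nu\ge1+\nu\log y$ and (3.4),
$$
\mathbb E_{\mathbb Q}[\mathbf 1_{\Omega_t}\log f_t(X_t)]\le\nu^{-1}\big(e^{\nu\mathcal R_t}-1+N^{-10}\big)\le3N^{-9/10}.
$$

Let $\rho_t^\omega$ be the law of $X_t$ given $g$ and $\omega$. The chain rule for relative entropy gives
$$
\mathbb E_{\mathbb Q}[\log f_t(X_t)\mid\omega]=\mathrm{KL}(f_t\mathbb P\,\|\,\mathbb P)\ge\mathbb E_g\,\mathrm{KL}(\rho_t^\omega\|\mu).
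$$
By Pinsker's inequality, convexity and (3.4), $\mathbb E\,\mathrm{TV}(\rho_t,\mu)\le N^{-2/5}$. This distance is nonincreasing in $t$, which proves part (a). ∎

## 5 Out-of-equilibrium trajectory: proof of Propositions 4.1 and 4.2

### 5.1 A maximum principle

*Proof of Proposition 4.1.* If $\kappa\notin[3\zeta,10]$, take $\mathcal A_k=\mathcal E\cap\{\mathsf e(X_0)\ge-\zeta/4\}$ and apply (3.1).

From now on let $\kappa\in[3\zeta,10]$, so that $1\le\lambda\le200\log p$. Put $\mathsf e_*=\min(\kappa,1)-2\zeta$ and
$$
W(\mathsf e)=\tfrac12(\kappa-\zeta-\mathsf e)^2+\kappa\zeta,\qquad V(x)=e^{nW(\min(\mathsf e(x),\mathsf e_*))},\qquad V_*=e^{nW(\mathsf e_*)}.
$$
Since $W(\mathsf e)\ge\kappa^2/2-\kappa\mathsf e$, we have $V\ge f_0$. Also $W(\mathsf e_*)\le\Xi+20\zeta$.

For $x$ with $\mathsf e=\mathsf e(x)\in[-\zeta/2,\mathsf e_*]$, let $\theta=(\kappa-\zeta-\mathsf e)/\kappa\in(0,1)$. Call $x$ *regular* if
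$$
\frac1N\sum_ic_i\,(e^{-\theta d_i}-1)\le-\frac1p .
$$

**Step 1: irregular points are rare.** For $\vartheta\in[0,1]$, the function $d\mapsto c(d)e^{-\vartheta d}$ is $1$-Lipschitz with values in $[0,1]$. Its mean under $\mathcal N(-2\lambda\mathsf e/\kappa,4\lambda)$ is
$$
G(\vartheta)=p^{-\mathsf e^2}\,\Psi(a-\vartheta),\qquad a=\frac{\kappa-\mathsf e}{2\kappa},\qquad
\Psi(s)=\mathbb E_{d\sim\mathcal N(0,4\lambda)}\frac{e^{sd}}{2\cosh(d/2)}.
$$
The function $\Psi$ is even and log-convex. Since $\lambda\ge1$, it satisfies
$$
\Psi(0)\ge\frac1{C\sqrt\lambda},\qquad \Psi(s)\ge\Big(1+\frac{s^2}C\Big)\Psi(0).
$$
As $\mathsf e^2\le1-2\zeta$, we get $G(0)\ge p^{-1+\zeta}$.

With $\zeta'=\zeta/\kappa$, we have $a\ge\zeta'$ and $a-\theta=-(a-\zeta')$. Evenness and log-convexity give
$$
\frac{G(\theta)}{G(0)}=\frac{\Psi(a-\zeta')}{\Psi(a)}\le\frac{\Psi(0)}{\Psi(\zeta')}\le1-\frac{\zeta^2}{C'} .
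$$
Apply Lemma 3.3 to $\vartheta=0$ and $\vartheta=\theta$, with $G=G(0)$ and $\chi=\zeta^2/(4C')$. Since $Np^{-1+\zeta}/n\to\infty$ as $p\to\infty$,
$$
\mathbb P_0(x\text{ is not regular}\mid\mathsf e(x)=\mathsf e)\le e^{-20n}. \tag{5.1}
$$

**Step 2: the events.** Let $\mathcal G$ consist of the regular points and all points with $\mathsf e>\mathsf e_*$. Set
$$
\mathcal A_k=\mathcal E\cap\{\mathsf e(X_0)\ge-\zeta/4\}\cap\{X_0,\dots,X_k\in\mathcal G\}.
$$
By (3.1) and (5.1), for each $j$,
$$
\mathbb Q\big(\mathsf e(X_0)\ge-\zeta/4,\ X_j\notin\mathcal G\big)\le e^{-n\kappa\zeta/4}+e^{11n-20n}.
$$
A union bound gives the stated estimate of $\mathbb Q(\mathcal A_k^c)$.

**Step 3: $V$ is almost a supersolution.** Let $P=N^{-1}\sum_i\Pi_i$ and work on $\mathcal E$, where $|d_i|\le C_p\sqrt N$. Let $\tilde V=e^{nW(\mathsf e)}$. At a regular point $x$,
$$
\tilde V(x^i)/\tilde V(x)=\exp\Big(-\theta d_i+\frac{d_i^2}{2n\kappa^2}\Big).
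$$
Using $c_ie^{-\theta d_i}\le1$,
$$
\frac{P\tilde V(x)}{\tilde V(x)}\le1-\frac1p+\frac{C_p}{N^2}\sum_id_i^2\le1 .
$$
Since $V\le\tilde V+V_*$ everywhere and $V(x)=\tilde V(x)$, it follows that $PV(x)\le V(x)+V_*$. At a point with $\mathsf e>\mathsf e_*$, we simply have $PV\le e^{C_p\sqrt N}V_*$.

Let $\tilde f_k$ be the $\mathbb P$-density of the law of $(g,X_k)$ restricted to $\mathcal A_k$. Then $\tilde f_0\le V$ and $\tilde f_k=\mathbf 1_{\mathcal G}P\tilde f_{k-1}$. By induction,
$$
\tilde f_k\le V+ke^{C_p\sqrt N}V_* .
$$
On $\{\mathsf e\ge\mathsf e_*\}$ we have $V=V_*$, and the claim follows. ∎

### 5.2 Separation of backward copies

*Proof of Proposition 4.2.* Let $\mathcal S$ be the set of $x$ that have at least $rN$ sites with $|d_i(x)|\le3$.

**Step 1: the trajectory stays in $\mathcal S$.** For the uniform start, Proposition 4.1 gives
$$
\mathbb Q(\mathsf e(X_j)>1-\varepsilon/2)\le4(j+1)e^{-n\zeta^2/32}+(j+1)e^{21\zeta n-\varepsilon^2n/8}.
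$$
For the stationary start this probability is at most $e^{-\varepsilon^2n/8}$. For both starts, (3.1) with $u=1/4$ gives $\mathbb Q(\mathsf e(X_j)<-1/2)\le2e^{-n/32}$.

Now let $|\mathsf e|\le1-\varepsilon/2$. Take $\psi$ piecewise linear, equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. With $\xi$ standard normal,
$$
\bar\psi\ge p^{-\mathsf e^2}\,\Pr(\sqrt\lambda|\xi|\le1)\ge2r .
$$
Lemma 3.3 gives $\mathbb P_0(x\notin\mathcal S\mid\mathsf e)\le4e^{-rN/40}$. By (3.1), passing to the law of $X_j$ costs a factor at most $e^{2n}$. Altogether,
$$
\mathbb Q(X_j\notin\mathcal S\text{ for some }j\le N^2)\le e^{-\zeta^2n/40}. \tag{5.2}
$$

**Step 2: separation for the stationary start.** In this case $Y_j=X_{t-j}$ and $Y_j'=X'_{t-j}$ are two Glauber chains from a common point. They update the same uniformly random sites, with independent randomness.

Let $\Delta_j$ be their Hamming distance. If the updated site has $|d_i(Y_j)|\le3$, the two new spins disagree with probability at least $1/(1+e^3)>0.047$, and also agree with at least this probability.

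So if $Y_j\in\mathcal S$ and $\Delta_j\le rN/100$, the distance increases with probability at least $0.04r$ and decreases with probability at most $0.01r$. With $\mathcal K_j=\{Y_0,\dots,Y_{j-1}\in\mathcal S\}$, this gives
$$
\mathbb E[2^{-\Delta_{j+1}};\mathcal K_{j+1}]\le(1-r/100)\,\mathbb E[2^{-\Delta_j};\mathcal K_j]+2^{1-rN/100}.
$$
For $j\ge N$, Markov's inequality yields $\mathbb Q(\mathcal K_j,\ \Delta_j\le rN/200)\le e^{-rN/400}$. The same argument applies to $N-\Delta_j$. Hence
$$
\mathbb Q\big(X_0,\dots,X_t\in\mathcal S,\ |R_{k,t}|>1-r/100\big)\le2e^{-rN/400}. \tag{5.3}
$$

**Step 3: the uniform start.** Outside an event of probability $3e^{-n/2}$, we have $\mathsf e(X_0),\mathsf e(X_0')\ge-1$ and $f_t(X_t)\ge e^{-n}$. The density (3.3) on $[0,t]$ is then at most $e^{5n}$. So (5.3) holds with right side $2e^{5n-rN/400}+3e^{-n/2}$.

Combine this with (5.2). Since $n=2N\log p/p$, the total is at most $e^{-N/p}$ for large $p$. ∎

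## 6 From overlaps to entropy: proof of Proposition 4.3

Write $f_t$ for $f_t^B$ in this section when $t\ge s$. At time $s$ this is the original density multiplied by $2^{|B|}\mathbf 1\{x_i=1\ \forall i\in B\}$, and afterward it evolves by the operators $\Pi_{i_k}$.

Each $\Pi_i$ contracts $L^q(\mathbb P)$. With gauge symmetry, this gives for $0<v\le1$ and every $\omega$,
$$
1\le\mathbb E_{\mathbb P}f_t^{1+v}\le2^{v|B|}e^{v(1+v)N\beta^2/2}\le e^{2vN}. \tag{6.1}
$$
Thus $\mathcal R_t$ is nonincreasing, $\mathcal R_s\le2N$, and $\mathcal Z_t\ge1/2$ for $t\le N^2$.

Fix $t$ with $s+TN\le t\le2T^3N$, and define the tilted law
$$
\tilde{\mathbb Q}=\mathcal Z_t^{-1}\mathbf 1_{\Omega_t}f_t(X_t)^\nu\,\mathbb Q^B,
$$
with expectation $\tilde{\mathbb E}$. The tilt is $\mathcal F_t$-measurable. Conditional expectations given $\mathcal F_t$, and backward copies, are taken under $\mathbb Q^B$ and are the same under $\tilde{\mathbb Q}$.

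### 6.1 Applying the logarithmic Sobolev inequality

Let $q=1+\nu$, $F=f_t^{q/2}$ and $U=\nabla\log f_t(X_t)$. For each $x$, the function $f_t(\cdot,x)$ is either identically zero or smooth and positive, so $F$ is smooth in $g$.

Fix $\omega$ and let $z=\mathbb E_{\mathbb P}f_t^q$. Jensen's inequality for $y\mapsto y\log y$, at $y=f_t^\nu$ under $f_t\mathbb P$, gives $\mathrm{Ent}_{\mathbb P}(F^2)\ge\nu^{-1}z\log z$. Applying it again, over $\omega$,
$$
\mathbb E_\omega[\mathbf 1_{\Omega_t}\mathrm{Ent}_{\mathbb P}(F^2)]\ge\mathcal Z_t\mathcal R_t .
$$

For any probability measure, Hölder's inequality gives $\|F\|_{2/q}^2\le\nu\|F\|_1^2+(1-\nu)\|F\|_2^2$. Hence $\Pi_if_t^q-(\Pi_if_t)^q\ge\nu\,\mathrm{Var}_iF$. The next site is uniform and $\Omega_{t+1}\subseteq\Omega_t$, so
$$
\mathbb E_\omega\Big[\mathbf 1_{\Omega_t}\sum_i\mathbb E_{\mathbb P}\mathrm{Var}_iF\Big]\le\frac N\nu(\mathcal Z_t-\mathcal Z_{t+1})\le N\mathcal Z_t(\mathcal R_t-\mathcal R_{t+1}).
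$$
Finally, $|\nabla F|^2\le f_t^q|\nabla\log f_t|^2$. Lemma 3.2 now yields
$$
\mathcal R_t\le Cp^3\big[N(\mathcal R_t-\mathcal R_{t+1})+\tilde{\mathbb E}|U|^2\big]. \tag{6.2}
$$

### 6.2 The gradient as a sum over past updates

Since $\nabla c_i=c_i(1-c_i)D_i\phi$,
$$
\nabla\Pi_if=\Pi_i\nabla f+c_i(1-c_i)\,D_if\;D_i\phi .
$$
Let $b_k\in[-1,1]$ be the backward flip probability (3.2) at $X_k$, minus $c_{i_k}(X_k)$. It equals $c_i(1-c_i)D_if_{k-1}/\Pi_if_{k-1}$, evaluated at $i=i_k$ and $X_k$.

The indicator inserted at time $s$ does not depend on $g$. Dividing the last display by $\Pi_if$ and iterating therefore gives
$$
U=\mathbb E\Big[-\alpha\phi(X_0)+\sum_{k=1}^tb_k\,D_{i_k}\phi(X_k)\ \Big|\ \mathcal F_t\Big], \tag{6.3}
$$
where $\alpha=1$ for the uniform start and $\alpha=0$ for the stationary start. Write $U=U^{\rm new}+U^{\rm old}$, where $U^{\rm new}$ collects the terms with $k>t-TN$.

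### 6.3 Recent updates

For $k>s$, the quantity
$$
\mathbb E[\log f_{k-1}(X_{k-1})\mid\omega,g,X_k]-\log f_k(X_k)
$$
is the relative entropy between two Bernoulli laws whose parameters differ by $b_k$. By Pinsker's inequality it is at least $2b_k^2$. Summing, and then using Jensen's inequality and $\Omega_t\subseteq\Omega_{t-TN}$,
$$
2\,\tilde{\mathbb E}\sum_{k>t-TN}b_k^2\le\tilde{\mathbb E}\log\frac{f_{t-TN}(X_{t-TN})}{f_t(X_t)}\le\frac1\nu\log\frac{\mathcal Z_{t-TN}}{\mathcal Z_t}=\mathcal R_{t-TN}-\mathcal R_t .
$$

Split the last $TN$ steps into $T$ blocks of length $N$. In one block, with update counts $\ell_i$, Lemma 3.1 and $|b_kb_l|\le(b_k^2+b_l^2)/2$ give
$$
\Big|\sum_kb_kD_{i_k}\phi(X_k)\Big|^2\le4\lambda p\sum_k(\ell_{i_k}+1)b_k^2\le4\lambda p\Big[(M+1)\sum_kb_k^2+\sum_i\ell_i^2\mathbf 1_{\ell_i>M}\Big].
$$
Take $M=\lceil40\log(1/\delta)\rceil$. On $\Omega_t$, the last sum is at most $Ce^{-M/2}\sum_ie^{\ell_i}\le C'\delta^{20}N$. By Cauchy–Schwarz over the blocks,
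$$
\tilde{\mathbb E}|U^{\rm new}|^2\le C\lambda p\big[TM(\mathcal R_{t-TN}-\mathcal R_t)+T^2\delta^{20}N\big]. \tag{6.4}
$$

### 6.4 Old updates

We first transfer $\mathsf D(\delta)$ to the tilted law. Fix $k\le t-TN$ and let $\mathcal B=\Omega_t\cap\{R_{k,t}^m>\delta^{20}\}$. Let $\pi=\mathbb Q(X_{s,i}=1\ \forall i\in B\mid\mathcal F_t)$.

The law of $(\omega,g,X_t)$ under $\mathbb Q^B$ has density $2^{|B|}\pi$ with respect to $\mathbb Q$. Given $\mathcal F_t$, each of the two copies is conditioned on an event of probability $\pi$. Therefore
$$
\mathbb Q^B(\mathcal B)\le2^{|B|}\,\mathbb E_{\mathbb Q}\min\big(\pi,\ \mathbb Q(\mathcal B\mid\mathcal F_t)/\pi\big)\le2^{|B|}\,\mathbb Q(\mathcal B)^{1/2}\le e^{-\delta N/4}.
$$
By Cauchy–Schwarz and (6.1), $\tilde{\mathbb Q}(\mathcal B)\le2e^{2\nu N-\delta N/8}\le2e^{-\delta N/10}$. Since $\delta\ge N^{-1/10}$, the variable
$$
\Theta=\max_{k\le t-TN}\mathbb E[R_{k,t}^m\mid\mathcal F_t]
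$$
satisfies $\tilde{\mathbb E}\Theta\le2\delta^{20}$.

For $k,l\le t-TN$, the conditional mean of $R(X_k,X_l')^m$ is the inner product of $N^{-m/2}\mathbb E[X_k^{\otimes m}\mid\mathcal F_t]$ with the same vector at time $l$. It is therefore at most $\Theta$. Also, as $m$ is even and large,
$$
\min(1,|R|+4/N)^{p-2}\le2R^m+C_pN^{-m}\le2R^m+\delta^{20}.
$$

The squared norm of a conditional expectation is the expected inner product of two conditionally independent copies. So $|\mathbb E[\phi(X_0)\mid\mathcal F_t]|^2\le N\beta^2\Theta$, and Lemma 3.1 gives
$$
|U^{\rm old}|^2\le2N\beta^2\Theta+8\lambda p\,(2\Theta+\delta^{20})\sum_{k,l\le t}\Big(\mathbf 1_{i_k=i_l}+\frac1N\Big).
$$
On $\Omega_t$, the double sum is at most $11\lceil t/N\rceil^2N\le44T^6N$. Hence
$$
\tilde{\mathbb E}|U^{\rm old}|^2\le C\lambda p\,T^6\delta^{20}N. \tag{6.5}
$$

### 6.5 Conclusion

For $\delta\le\delta_0$ and large $p$, we have $T\ge p^{10}$ and $T^7\le1/\delta$. Combining (6.2), (6.4) and (6.5),
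$$
\mathcal R_t\le p^5\big[N(\mathcal R_t-\mathcal R_{t+1})+TM(\mathcal R_{t-TN}-\mathcal R_t)\big]+\tfrac12\delta^{19}N. \tag{6.6}
$$

Let $t_j=s+j(T+1)N$. Some $t\in[t_{j+1}-N,t_{j+1})$ satisfies $N(\mathcal R_t-\mathcal R_{t+1})\le\mathcal R_{t_j}-\mathcal R_{t_{j+1}}$. Apply (6.6) at this $t$. With $\Gamma=2p^5TM$, monotonicity gives
$$
\mathcal R_{t_{j+1}}\le\Gamma(\mathcal R_{t_j}-\mathcal R_{t_{j+1}})+\tfrac12\delta^{19}N .
$$
So an upper bound on $\mathcal R_{t_j}-\frac12\delta^{19}N$ contracts by the factor $\Gamma/(\Gamma+1)$ in each round.

Since $\mathcal R_s\le2N$, we reach $\mathcal R_{t_j}\le\delta^{19}N$ at $j=\lceil(\Gamma+1)\log(4\delta^{-19})\rceil$. For this $j$,
$$
j(T+1)\le Cp^5T^2\log^2(1/\delta)\le T^3 .
$$
All times used are thus at most $2T^3N$, as required. Monotonicity extends the bound to later times. ∎

## 7 From entropy to overlaps: proof of Proposition 4.4

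We show that, for both starts and all $s\le t\le N^2$ with $t-s\ge T^3N$,
$$
\mathbb Q(\Omega_t,\ |R_{s,t}|>\delta)\le e^{-\delta^{16}N}. \tag{7.1}
$$
This implies $\mathsf D(\delta^{16})$, because $m\ge320$ and $T(\delta^{16})\ge T(\delta)^3$.

**Case 1: $s\le T^3N$.** Fix a set $B$ of size $b=\lfloor\delta N/4\rfloor$. Let $\pi_B$ be the law of $X_{s,B}=(X_{s,i})_{i\in B}$ given $\mathcal F_t$, so that $f_t^B=2^b\pi_B(\mathbf 1)f_t$. By gauge symmetry, Markov's inequality and Proposition 4.3,
$$
\mathbb Q\big(\Omega_t,\ 2^b\pi_B(X_{s,B})f_t(X_t)>e^{\delta^4N}\big)=\mathbb Q^B\big(\Omega_t,\ f_t^B(X_t)>e^{\delta^4N}\big)\le e^{-\delta^5N/200}.
$$
Also $f_t(X_t)\ge e^{-\delta^4N}$ except with probability $e^{-\delta^4N}$. On $\Omega_t$ and outside these two events,
$$
\pi_B(X_{s,B})\le2^{-b}e^{2\delta^4N}. \tag{7.2}
$$

Condition on $\mathcal F_t$ and $X'$, so that $X_{s,B}$ has law $\pi_B$. By Hoeffding's inequality, at most a fraction $2e^{-b\delta^2/8}$ of $\{-1,1\}^B$ has normalized overlap above $\delta/2$ in absolute value with $X'_{s,B}$. The probability that $X_{s,B}$ is such a point and satisfies (7.2) is therefore at most $2e^{2\delta^4N-b\delta^2/8}$.

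Now average over a uniformly random $B$ of size $b$. By Hoeffding's inequality for sampling without replacement, the overlap on $B$ is within $\delta/2$ of $R_{s,t}$ except with probability $2e^{-b\delta^2/8}$. Since $b\delta^2/8\ge\delta^3N/40$, we conclude that
$$
\mathbb Q(\Omega_t,\ |R_{s,t}|>\delta)\le e^{-\delta^6N}. \tag{7.3}
$$

**Case 2: stationary start, any $s$.** Shift time by $s$. The event $\Omega_t$ implies the corresponding event for the shifted sites, so (7.3) still holds.

**Case 3: uniform start, $s>T^3N$.** Proposition 4.3 with $B=\emptyset$ and conditioning time $0$ gives
$$
\mathbb Q(\Omega_s,\ f_s(X_s)>e^{\delta^7N})\le e^{-\delta^8N/200}.
$$
The same holds for $X_s'$. Moreover $f_t(X_t)\ge e^{-\delta^7N}$ except with probability $e^{-\delta^7N}$. On $\Omega_t$ and outside these events, the density (3.3) on $[s,t]$ is at most $e^{3\delta^7N}$. By Case 2,
$$
\mathbb Q(\Omega_t,\ |R_{s,t}|>\delta)\le e^{3\delta^7N-\delta^6N}+2e^{-\delta^8N/200}+e^{-\delta^7N}\le e^{-\delta^{16}N}.
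$$
This proves (7.1). ∎

## 8 Slow mixing in the complementary regime: proof of Theorem 2.1(b)

Assume $\kappa\ge1+\varepsilon$ and $\beta\le1/2$. We exhibit a set that carries almost all of $\mu$ and almost none of $\rho_t$. Put
$$
w_j=1-e^{-2pj/N},\qquad w_*=\frac{\kappa-1}{\kappa-1/2},
$$
and let $J$ be the largest integer with $w_J\le w_*$. Then $J\le N/2$ and $w_J\to w_*$ as $N\to\infty$.

Call $y$ *isolated* if $|\mathsf e(y)-\kappa|\le\zeta$ and, for all $0\le j\le J$,
$$
\sum_{z:\ \mathrm{dist}(z,y)=j}e^{n(\mathsf e(z)-\kappa)/2}\le e^{n[\zeta-(\kappa-1)w_j/3]}, \tag{8.1}
$$
where $\mathrm{dist}$ is the Hamming distance.

**Lemma 8.1.** *There is $c_1>0$ such that $\mathbb E\,\mu(\text{not isolated})\le e^{-c_1N}$.*

*Proof.* Work first under $\mathbb P$, given $y$ and a value of $\mathsf e(y)$ within $\zeta$ of $\kappa$. Let $u=pj/N$ and $w=w_j$. A point $z$ at distance $j$ has
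$$
\mathsf e(z)\sim\mathcal N\big(\varrho\,\mathsf e(y),\,(1-\varrho^2)/n\big),\qquad \varrho=(1-2j/N)^p\in[0,1-w].
$$
The number of such points is at most $(eN/j)^j\le\exp(n[u/2+1/(2\log p)])$.

The function $\kappa\varrho/2-\varrho^2/8$ increases on $[0,1]$. So the left side of (8.1) has conditional mean at most
$$
\exp\Big(n\Big[\frac{3\zeta}4+\frac12\Big(u-\kappa w+\frac{2w-w^2}4\Big)\Big]\Big).
$$
Since $u=-\frac12\log(1-w)$ and $w/(1-w)\le2(\kappa-1)$,
$$
u-\kappa w+\frac{2w-w^2}4\le-(\kappa-1)w+\frac{w^3}{6(1-w)}\le-\frac23(\kappa-1)w .
$$
Markov's inequality gives $\mathbb P(\text{not isolated})\le2e^{-n\zeta^2/2}+Ne^{-n\zeta/4}$.

To return to $\mu$, note that for any $c_2>0$,
$$
\mathbb E\,\mu(\text{not isolated})\le\mathbb P_0(Z<e^{-c_2N}\mathbb EZ)+e^{c_2N}\,\mathbb P(\text{not isolated}).
$$
For $\beta\le1/2$ and independent uniform $x,x'$,
$$
\mathbb EZ^2/(\mathbb EZ)^2\le\mathbb E\,e^{NR(x,x')^2/4}\le\sqrt2 .
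$$
The Paley–Zygmund inequality and Gaussian concentration of $\log Z$ show that the first term is exponentially small. Taking $c_2$ small completes the proof. ∎

*Proof of Theorem 2.1(b).* Let
$$
\mathsf e_1=\kappa-\tfrac23(\kappa-1)w_*+3\zeta .
$$
By the choice of $\zeta$, we have $1+\zeta\le\mathsf e_1<\kappa-\zeta$. If $y$ is isolated, (8.1) shows that every point at distance exactly $J$ from $y$ has energy at most $\mathsf e_1$.

Let $S(y)$ be the set of $z$ with $\mathrm{dist}(z,y)\le J$ and $\mathsf e(z)\in[\mathsf e_1-\zeta,\mathsf e_1]$. For isolated $y$, (8.1) gives
$$
\sum_{z\in S(y)}e^{H(z)-H(y)}\le e^{n\kappa\zeta}\,e^{n(\kappa-1/2)(\mathsf e_1-\kappa)}\,Ne^{n\zeta}\le Ne^{n[-\frac23(\kappa-1)^2+5\kappa\zeta]}. \tag{8.2}
$$

Take the uniform start. Suppose that $\mathcal A_t$ holds, $\mathsf e(X_0)\le1$, and $X_t=y$ is isolated. Let $k<t$ be the last time at which $\mathsf e(X_k)\le\mathsf e_1$.

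After time $k$ the path never visits a point at distance exactly $J$ from $y$, so $\mathrm{dist}(X_k,y)\le J$. On $\mathcal E$, one step changes the energy by $o(1)$. Therefore $X_k\in S(y)$.

Let $\tilde f_k$ be the density in Proposition 4.1. Bounding the transition probability from $z$ to $y$ by one,
$$
\mathbb Q\big(\mathcal A_t,\ \mathsf e(X_0)\le1,\ X_t\text{ isolated}\big)\le\sum_{k<t}\mathbb E_{\mathbb P}\Big[\mathbf 1\{y\text{ isolated}\}\sum_{z\in S(y)}\tilde f_k(z)\,e^{H(z)-H(y)}\Big].
$$
Points of $S(y)$ have energy at least $1$. By Proposition 4.1 and (8.2), the right side is at most
$$
t^2N\exp\Big(n\Big[\Xi-\tfrac23(\kappa-1)^2+26\kappa\zeta\Big]\Big).
$$

Both for $\kappa\le10$ and for $\kappa>10$, we have $\frac23(\kappa-1)^2-\Xi\ge(\kappa-1)^2/25$. Also $26\kappa\zeta\le(\kappa-1)^2/50$. Hence
$$
\mathbb E\,\rho_t(\text{isolated})\le4(t+1)e^{-n\zeta^2/32}+e^{-n/2}+t^2Ne^{-n\varepsilon^2/50}.
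$$
This is exponentially small for $t\le e^{c_0N}$ if $c_0$ is small enough. Together with Lemma 8.1, it proves part (b). ∎
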